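\documentclass[12pt]{amsart}

\usepackage{amsthm}
\usepackage{amsmath, amssymb}
\swapnumbers

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Coro}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}

\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\newcommand{\mS}{\mathcal{S}}

\begin{document}

\title{Heegaard genus bounds the number of stabilizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the number of stabilizations needed to relate two Heegaard splittings of a closed orientable 3-manifold is bounded by a function of the Heegaard genus of the manifold, however large the genera of the splittings are. In particular, splittings of genera $p \geq q$ have a common stabilization of genus $p + s(q)$, for a function $s$ that does not depend on the manifold. The best previous general bound was $\frac{3}{2}p + 2q - 1$.
\end{abstract}

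\maketitle

\section{Introduction}

Let $M$ be a closed, connected, orientable 3-manifold. A \textit{Heegaard splitting} $(\Sigma, H^-, H^+)$ is a decomposition of $M$ into two handlebodies $H^\pm$ with common boundary $\Sigma$. We usually denote it by $\Sigma$, and we require isotopies to respect the labels on the handlebodies. The \textit{Heegaard genus} of $M$ is the least genus of a splitting. A \textit{stabilization} of $\Sigma$ is its connected sum with a splitting of $S^3$, and is determined up to isotopy by its genus. By the Reidemeister--Singer theorem, any two splittings of $M$ have a common stabilization. The stabilization problem \cite[Problem 3.89]{kirby} asks how many stabilizations are needed.

\begin{Thm}
\label{mainthm}
There is a function $s$ with the following property. If $M$ has Heegaard genus at most $q$, then any two Heegaard splittings of $M$ of genus at most $p$ have a common stabilization of genus $p + s(q)$.
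\end{Thm}

It was once expected that a single stabilization always suffices. Hass, Thompson and Thurston~\cite{htt} found genus $q$ splittings that must be stabilized $q$ times before an isotopy can interchange their handlebodies, and Johnson~\cite{flip} showed that this happens whenever $q \geq 2$ and the Hempel distance is at least $4q$. Bachman~\cite{bachman}, Johnson~\cite{below} and Takao~\cite{takao} gave examples in which the labels are ignored. Thus $s(q) \geq q$ for $q \geq 2$, and the number of stabilizations must depend on the Heegaard genus. Theorem~\ref{mainthm} says that it need not depend on anything else. Note that a single manifold can have unstabilized splittings of arbitrarily large genus~\cite{kobayashi}.

The known general upper bounds allow more and more stabilizations as the larger genus grows. For splittings of genera $p \geq q$, Rubinstein and Scharlemann~\cite{rs} proved a linear bound in non-Haken manifolds. Johnson~\cite{upper} found a common stabilization of genus at most $\frac{3}{2}p + 2q - 1$ in every closed orientable manifold, which permits about $p/2$ stabilizations of the larger splitting. The following consequence of Theorem~\ref{mainthm} removes this term.

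\begin{Coro}
\label{maincoro}
Splittings of genera $p \geq q$ have a common stabilization of genus $p + s(q)$. In a manifold of Heegaard genus $q$, the handlebodies of any splitting can be interchanged by an isotopy after $s(q)$ stabilizations.
\end{Coro}

The examples suggest that one might take $s(q) = q$. We do not prove this. Our function is far from linear, so Johnson's bound remains better when $p$ and $q$ are comparable.

Most of the paper is devoted to the next theorem. The bound in~\cite{upper} is used only in deducing Theorem~\ref{mainthm} from it.

\begin{Thm}
\label{reducethm}
For every $q$ there are numbers $\sigma$ and $p_0$ such that, if $M$ has Heegaard genus at most $q$, then every genus $p$ splitting of $M$ has a common stabilization of genus $p + \sigma$ with some splitting of genus at most $p_0$.
\end{Thm}

The idea is as follows. Suppose a submanifold $X$ is made of a few handlebodies of small genus, and a spine for $\Sigma$ meets $X$ in a graph of very negative Euler characteristic. After some stabilizations we can erase this graph, and end with a splitting of smaller genus than $\Sigma$. The number of stabilizations is controlled by how often the spine crosses the boundaries of the handlebodies. To find $X$, we slice $M$ using a minimal genus splitting. The region between two slices is not good enough, because the spine may cross it a huge number of times and may meet it in many small trees. We show that nearly all of these trees are stacked in a bounded number of parallel families. Such a family can be cut out of $X$, or followed from one region to the next, at bounded cost. A count then produces $X$.

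Several ingredients come from earlier work. We use the untelescoping of Scharlemann and Thompson~\cite{thin}, Scharlemann's local detection theorems~\cite{local}, and the finiteness theorem of Eudave-Mu\~noz and Shor~\cite{es}. The sweep-out argument in Section~\ref{slicesect} follows~\cite{rs}, and similar positions appear in~\cite{li}, \cite{flip} and~\cite{upper}. Stabilizing a splitting until it is an amalgamation along a given surface was studied by Derby-Talbot~\cite{dt}.

\section{Morse functions and stabilization}
\label{morsesect}

Let $N$ be a compact orientable 3-manifold and let $u$ be a Morse function on $N$ that takes its minimum along $\partial N$. A neighborhood of $\partial N$ and the descending manifolds of index zero and one is one side of a Heegaard splitting of $N$. The \textit{weight} of this splitting is the number of index one critical points minus the number of index zero critical points. If $N$ is closed and connected, the genus is the weight plus one.

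Along a generic path of functions, the splitting changes only when a pair of critical points of indices one and two is born or dies, and then it changes by a stabilization or destabilization~\cite{laudenbach}. In particular, if a manifold is built in stages, destabilizing one stage destabilizes the whole.

Call $N$ \textit{simple} if it is a handlebody or the product of a closed surface with an interval. By~\cite{crossi}, every splitting as above of a simple manifold is a stabilization of one with weight at most one.

Let $f$ be a Morse function on $M$, and let $F$ be a two-sided surface missing its critical points. A critical point of $f|_F$ \textit{points into} the side of $F$ on which $f$ increases. For a compact submanifold $X$, let $a(X)$ be the number of index one minus the number of index zero critical points of $f$ in $X$. Let $i(X)$ be the number of local minima of $f|_{\partial X}$ that point into $X$, and define
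\[ e(X) = i(X) - a(X). \]
This number plays the role of the Euler characteristic of the part of the spine in $X$.

\begin{Lem}
\label{eraselem}
Suppose $f$ determines a genus $p$ splitting $\Sigma$ of $M$. Let $E \subset X$ be a properly embedded two-sided surface that cuts $X$ into $r$ simple manifolds. Suppose $\partial X$ and $E$ miss the critical points of $f$, and the restrictions of $f$ to $\partial X$, $E$ and $\partial E$ are Morse, with $\nu$ critical points in all. Then $\Sigma$ has a common stabilization of genus at most $p + \nu$ with a splitting of genus at most
\[ p + e(X) + r + \sum_F (1 - \chi(F)), \]
where $F$ runs over the components of $\partial X$ and of $E$.
\end{Lem}

\begin{proof}
We use the following construction twice. Let $u$ be zero on $\partial N$, and positive and Morse in the interior. Let $F \subset N$ be a properly embedded two-sided surface in general position, with collar coordinate $\rho$. For a bump function $\psi$ with $\psi(0) = 1$ and a small $\delta > 0$, put
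\[ u_\lambda = (1 - \lambda \psi(\rho/\delta))\, u, \qquad 0 \leq \lambda \leq 1. \]
New critical points appear only near the critical points of $u|_F$. One of index $k$ gives birth to a single pair, of indices $k$ and $k+1$. As $\lambda \to 1$, the first converges to $F$, while the second stays on the side of $F$ where $u$ decreases. So the splitting is stabilized once for each saddle of $u|_F$. For $\lambda$ near 1, the function $u_\lambda$ first builds a neighborhood of $\partial N \cup F$, following the handle decomposition of $F$ given by $u|_F$, and then builds the rest of $N$.

Assume $f > 0$ and apply this with $N = M$, $u = f$ and $F = \partial X$. The complement of $X$ receives weight $a(M \setminus X) + i(X)$. Then apply it with $N = X$ and $F = E$, to the restriction of $u_1$. We may take $E$ to be vertical in the collar of $\partial X$. Then $u_1|_E$ has the critical points of $f|_E$, and at most one more for each critical point of $f|_{\partial E}$. Altogether we have stabilized at most $\nu$ times.

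Now destabilize. Simplify the handle decompositions of $\partial X$ and $E$ until each component $F$ contributes $1 - \chi(F)$ to the weight. Destabilize each simple manifold until it contributes at most one. Since $a(M \setminus X) + i(X) = p - 1 + e(X)$, the lemma follows.
\end{proof}

\begin{Def}
A genus $p$ splitting is \textit{$\sigma$-minimal} if it has no common stabilization of genus $p + \sigma$ with a splitting of genus less than $p$.
\end{Def}

A $\sigma$-minimal splitting is unstabilized. Our goal is to bound its genus when $\sigma$ is large compared to the Heegaard genus of $M$.

\section{Slicing an untelescoped splitting}
\label{slicesect}

Until Section~\ref{proofsect}, we assume that $M$ is irreducible, $\pi_1(M)$ is not cyclic, $M$ has Heegaard genus $q$, and $\Sigma$ is an unstabilized splitting of genus $p$. The letter $c$ denotes constants that depend only on $q$. The \textit{area} of a surface $G$ is $x(G) = -\chi(G)$.

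By~\cite{thin}, there are closed incompressible \textit{thin} surfaces, none of them spheres, that cut $M$ into connected \textit{blocks} $N_j$ with the following properties. Each block has a strongly irreducible splitting $(\Sigma_j, H_j^-, H_j^+)$, both compression bodies contain essential disks, and these splittings amalgamate to $\Sigma$. We call $\Sigma_j$ a \textit{thick} surface, $H_j^-$ a \textit{lower} compression body and $H_j^+$ an \textit{upper} one. A \textit{meridian} is the boundary of an essential disk in some $H_j^\pm$. Strong irreducibility means that every meridian of $H_j^-$ meets every meridian of $H_j^+$. Let $\Lambda$ be the union of the thin and thick surfaces.

\begin{Lem}
\label{factslem}
\begin{enumerate}
\item No component of $\Lambda$ has cyclic image in $\pi_1(M)$.
\item If an essential loop in $\Lambda$ bounds a disk in $M$ that is transverse to $\Lambda$ along its boundary, then the loop is a meridian.
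\item Let $U$ be a solid torus whose boundary meets $\Lambda$ in longitudes that are essential in $\Lambda$. Then each component of $\Lambda \cap U$ is either an annulus or a compressible part of a thick surface with area two. We call the latter a \emph{bead}. A collection of such solid tori with disjoint interiors contains at most one bead from each thick surface.
\item No five thin surfaces are parallel.
\end{enumerate}
\end{Lem}

\begin{proof}
The thin surfaces are $\pi_1$-injective, and $\Sigma_j$ carries $\pi_1(N_j)$. This gives (1). For (2), isotope the disk into a block and apply the no nesting lemma~\cite[Lemma 2.2]{local}.

For (3), cut $U$ along the thin surfaces, which meet it in annuli, and apply~\cite[Theorem 3.3]{local}. That theorem says that a strongly irreducible surface meeting the boundary of a solid torus in essential non-meridional loops meets the solid torus in annuli and at most one other component, made by attaching a tube to one or two annuli. If this component occurs, the surface is incompressible outside the solid torus.

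Five parallel thin surfaces of genus $h$ would bound four consecutive product blocks. By~\cite{crossi}, each has the genus $2h$ splitting with both boundary components on one side. The middle two amalgamate to a genus $3h$ splitting that separates the boundary components. This is stabilized by~\cite{crossi}, so $\Sigma$ is stabilized.
\end{proof}

\begin{Def}
A \textit{slicing} is a sequence of regular levels $S_1, \dots, S_n$, without sphere components, of a Morse function $g$ on $M$ that determines a genus $q$ splitting. Their union $\mS$ cuts $M$ into \textit{elementary slabs}. A \textit{slab} is either an elementary slab or a union of consecutive elementary slabs that are products.
\end{Def}

Levels and slabs may be disconnected. A product slab is understood to run from one level to the next.

\begin{Lem}
\label{slicelem}
Each $S_i$ has total genus at most $q$. Each component of a slab is irreducible and has Heegaard genus at most $q$. All but $6q$ elementary slabs are products. If $D$ is a compressing disk for $S_i$ in an adjacent elementary slab, then compressing $S_i$ along $D$ and discarding any sphere produces another slicing.
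\end{Lem}

\begin{proof}
The genus $q$ splitting compresses to $S_i$ and to Heegaard surfaces for the components of the slabs. Suppose one of these components contains an essential sphere. By Haken's lemma~\cite{haken}, we can take it to meet the Heegaard surface in one loop. It bounds a ball in $M$ that contains a component of some level. So the genus $q$ splitting has a summand of positive genus in a ball, contradicting the minimality of $q$.

Choose $g$ with as few critical points as possible for the given slicing. Each index zero point lies in its own component of an elementary slab. This component is not a ball, so it contributes a loop to the spine. Hence there are at most $q$ points of index zero and at most $2q$ of index one. The same holds for indices three and two, so at most $6q$ elementary slabs contain critical points.

If $\partial D$ lies in a torus, then $D$ lies in a solid torus component of the slab, which we merge with the neighboring slab. Otherwise, by~\cite[Lemma 1.1]{cg} and irreducibility, $D$ can be isotoped to meet the Heegaard surface of the slab in one loop. It is then the core or cocore of a handle, and we move this handle to the neighboring slab.
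\end{proof}

A \textit{fold} in a slab $Y$ is a solid torus $U \subset Y$ whose boundary is the union of two annuli, parallel through $U$, such that one lies in $\partial Y$ and meets $\Lambda$, while the other is properly embedded in $Y$ and misses $\Lambda$.

\begin{Lem}
\label{positionlem}
After an isotopy of $\Lambda$, there is a slicing transverse to $\Lambda$ such that:
\begin{enumerate}
\item Every loop of $\Lambda \cap \mS$ is essential in $\Lambda$ and is not a meridian.
\item $\mS$ meets each $H_j^\pm$ in an incompressible surface.
\item No slab contains a fold.
\item In each elementary slab $Y$, every component of $\Lambda \cap Y$ has area at most three, and all but two of those with positive area are compressible in $Y$.
\end{enumerate}
\end{Lem}

\begin{proof}
Start with a Morse function $g$ for a genus $q$ splitting, with one minimum, one maximum and critical points ordered by index. Sweep out each block by copies $\Sigma_{j,t}$ of $\Sigma_j$. By general position, every restriction of $g$ to $\Sigma_{j,t}$ has finitely many critical points, each of Morse or birth-death type, and their values are distinct except for at most one pair.

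Let $A^\pm$ be the set of $t$ such that some regular level loop of $g$ in $\Sigma_{j,t}$ is a meridian on the $\pm$ side. These sets are open, and they are disjoint by strong irreducibility. Small values of $t$ lie in $A^-$ and large values in $A^+$, because the level loops near the edges of the spines are meridians. So some $t$ lies in neither set, and we take $\Sigma_j = \Sigma_{j,t}$. We may assume that $g$ is Morse with distinct critical values on the thin surfaces, and that different components of $\Lambda$ have no critical value in common.

Choose regular levels of $g$ that separate the critical values of $g$ and $g|_\Lambda$, and omit those that are spheres. By Lemma~\ref{factslem}(2), any level loop that bounds a disk in a level is inessential in $\Lambda$.

Suppose some loop of $\Lambda \cap \mS$ is inessential in $\Lambda$, and take an innermost disk in $\Lambda$. If its boundary is essential in $\mS$, compress $\mS$ along it. Otherwise isotope $\mS$ across a ball. Neither move disturbs the loops that are essential in $\Lambda$. Repeating, we reach (1).

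Now let $G$ be a component of $\Lambda \setminus \mS$. Deleting from $G$ the disks bounded by the original inessential loops leaves a connected surface between two consecutive original levels. It contains at least $x(G)$ critical points. By Lemma~\ref{factslem}(1), it does not lie in a ball bounded by an omitted level. Thus $\Lambda$ has area at most two in each elementary slab, all of it in one component of $\Lambda$. Moreover, each component of $\Lambda$ has area two in at most one elementary slab, namely the one that contained its double critical level.

We next apply two moves as long as possible. If (2) fails, we compress $\mS$ along a disk in the complement of $\Lambda \cup \mS$. If there is a fold $U$, we push $\Lambda \cap U$ out of $U$ through the annulus in $\partial Y$. The first move simplifies $\mS$. The second deletes loops of $\Lambda \cap \mS$ and creates none. So the process stops, and then (1), (2) and (3) hold.

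Only the second move carries area from one elementary slab to another. By Lemma~\ref{factslem}(3), what it carries consists of annuli and beads. The area of such a bead lies in a single elementary slab, because a pair of pants in an elementary slab is incompressible by (1), so it is $\pi_1$-injective in the slab and cannot lie in $U$. By induction, the only area of $\Sigma_j$ that ever moves is that of its double critical level. Once it has moved, it lies in a connected subsurface containing a meridian. By (2), a component of $\Lambda \cap Y$ containing a meridian is compressible in $Y$. This proves (4).
\end{proof}

Fix such a slicing. The loops of $\Lambda \cap \mS$ bound no disks in $\mS$ or in the slabs. A component of $\Lambda \cap Y$ is compressible in the slab $Y$ if and only if it contains a meridian. No annulus of $\mS \cap H_j^\pm$ is parallel into $\partial H_j^\pm$, since an innermost one would give a fold.

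\section{Counting handles in slabs}
\label{countsect}

An annulus of $\mS \cap H_j^\pm$ is \textit{spanning} if it runs from the thick surface to a thin one. Otherwise both of its boundary loops lie in the thick surface. We then call it \textit{low} if it lies in $H_j^-$ and \textit{high} if it lies in $H_j^+$.

\begin{Lem}
\label{functionlem}
There is a Morse function $f$ on $M$ that determines $\Sigma$ and is constant on each component of $\Lambda$. Its critical points of index zero and one lie in the lower compression bodies, and the others lie in the upper ones. The restriction $f|_{\mS}$ has
\begin{enumerate}
\item no critical points on a spanning annulus,
\item one minimum and one saddle on each low annulus, both pointing into the same side,
\item one maximum and one saddle on each high annulus, and
\item at most $5x(P) + 4$ critical points on any other component $P$ of $\mS \setminus \Lambda$.
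\end{enumerate}
\end{Lem}

\begin{proof}
Let $H$ be a lower compression body. Boundary compress $\mS \cap H$ toward $\partial_+ H$ along essential arcs as long as possible. What remains consists of disks, vertical annuli, and components that miss $\partial_+ H$ and so are parallel into $\partial_- H$. Build $H$ from $\partial_- H \times I$ and 0- and 1-handles so that the disks are cocores of 1-handles and the other components lie in the product. In the corresponding Morse function, each disk has a single minimum, the annuli have no critical points, and the remaining components can be given as few as possible. Undoing the boundary compressions in a collar of $\partial_+ H$ adds one saddle for each. A component $P$ produces at most $x(P) + 1$ disks, which gives the stated counts. By subdividing the 1-handles, we can make each minimum point into whichever side we like. Treat the upper compression bodies in the same way, upside down.
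\end{proof}

From now on $a$, $i$ and $e$ refer to this function. A \textit{piece} of a slab $Y$ is the closure of a component of $Y \setminus \Lambda$, and its \textit{faces} are the components of its intersection with $\partial Y$. A piece is \textit{tame} if all its faces are annuli. All but $c$ pieces of $Y$ are tame. A \textit{source} is a piece of a lower compression body that meets no thin surface.

For a union of pieces $X$, let $n(X)$ be the number of low annuli in $\partial X$. In computing $i(X)$ we count only minima in $\mS \cap \partial X$. If $X$ and $X'$ have disjoint interiors, then
\begin{equation}
\label{addeq}
e(X \cup X') = e(X) + e(X') - \#\{\text{minima of $f|_\mS$ in } X \cap X'\}.
\end{equation}
A tame upper piece has $a = e = n = 0$.

\begin{Lem}
\label{piecelem}
Let $Z$ be a tame lower piece, and let $Z_+$ and $Z_-$ be its intersections with the thick and thin surfaces. Then
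\[ 2a(Z) = x(Z_+) - x(Z_-), \qquad 2n(Z) = |\partial Z_+| - |\partial Z_-|. \]
If $Z$ is a source then $e(Z) \leq 1$, and otherwise $e(Z) \leq 0$. If $e(Z) = 1$, then $Z$ is a handlebody of genus $i(Z) \geq 1$, and $\pi_1(Z)$ is generated by cores of its faces. For pieces that are not tame, the formula for $a$ and the bounds on $e$ hold up to an error of at most $c$.
\end{Lem}

\begin{proof}
Up to homotopy, $Z$ is built from $Z_-$ with one $k$-cell for each index $k$ critical point of $f$ in $Z$, and one for each index $k$ critical point on a face that points into $Z$. A low annulus pointing into $Z$ contributes a vertex and a loop at that vertex, and the loop is its core. So $a(Z) = \chi(Z_-) - \chi(Z)$, and $2\chi(Z) = \chi(\partial Z)$ gives the first formula. The second counts the boundary loops of the faces.

Deleting the loops leaves a connected complex, whose Euler characteristic relative to $Z_-$ is $e(Z)$. This gives the bounds. If $e(Z) = 1$ then this complex is a tree, so the loops freely generate $\pi_1(Z)$. There is at least one, since $Z$ is not a ball. Faces that are not annuli contribute at most $c$ further cells.
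\end{proof}

A \textit{chamber} is a simple manifold that is a union of pieces, possibly from different slabs. Its boundary is made of \textit{walls} in $\Lambda$ and faces in $\mS$. We say $X$ has \textit{complexity at most $k$} and \textit{size at most $l$} if it is a union of chambers with disjoint interiors, where the number of chambers, the number of walls and faces, and their total area are each at most $k$, and the faces contain at most $l$ low annuli.

\begin{Lem}
\label{isolem}
There is an absolute constant $c_0$ such that, if $X$ has complexity at most $k$ and size at most $l$, and $\Sigma$ is $\sigma$-minimal for some $\sigma \geq c_0(k+l)$, then $e(X) \geq -c_0 k$.
\end{Lem}

\begin{proof}
Push each wall slightly into its chamber, by different amounts for different chambers. The union $X'$ of the chambers is now a manifold, in which they meet along a surface $E$ made of parts of faces. Round the corners, and perturb along the walls, where $f$ is constant. We can do this so that the restrictions of $f$ to $\partial X'$, $E$ and $\partial E$ have $O(k)$ critical points apart from those on low and high annuli. In a sequence of adjacent annuli there is a low one between any two high ones, so there are $O(k+l)$ critical points in all. Also $e(X') \leq e(X) + O(k)$. Now apply Lemma~\ref{eraselem}.
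\end{proof}

The bound on $e(X)$ does not involve $l$, which is essential below.

Call a source a \textit{rectangle} if it is the product region between two parallel annuli of $\Lambda \cap Y$.

\begin{Lem}
\label{partitionlem}
For every $L$ that is large enough in terms of $q$, we can cut $M$ into $N$ slabs, with
\[ NL \leq 12p + 30qL, \]
each of which is either \emph{special} or \emph{ordinary}. A special slab is elementary. An ordinary slab is a product, its pieces other than rectangles have at most $6L + c$ low faces in all, and every union $X$ of its pieces has $a(X) \leq 2L + c$.
\end{Lem}

\begin{proof}
For a slab or piece $X$, let $\mu(X)$ be $3a(X)$, plus the number of minima on its faces pointing out, minus the number pointing in. This is additive, and its total over $M$ is $3(p-1)$. For a tame piece, $\mu(Z) = n(Z) - 2e(Z) + a(Z)$.

We claim that a tame piece has $\mu(Z) \geq a(Z) \geq 0$, and $\mu(Z) \geq n(Z)/3$ unless it is a rectangle. This is clear if $e(Z) \leq 0$. If $e(Z) = 1$, then $a(Z) = i(Z) - 1 \geq 0$. In this case $n(Z) \geq 2$, since otherwise $Z$ is a solid torus with one longitudinal face, which gives a fold. The claim follows unless $n(Z) = 2$ and $a(Z) = 0$, and then $Z$ is a rectangle. For the other pieces these inequalities hold up to an error of $c$. In particular $\mu(Y) \geq -c$ for every slab.

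Declare an elementary slab special if it is not a product or has $\mu > L$. Group the others in order, ending a group as soon as its $\mu$ reaches $L$ or a special slab comes next. The groups are the ordinary slabs, and have $\mu \leq 2L$. If $N_1$ slabs have $\mu \geq L$, then $N \leq 2N_1 + 12q + 1$. Since $3p \geq N_1 L - cN$, the bound on $NL$ holds once $L \geq 4c$.
\end{proof}

\section{Families of parallel surfaces}
\label{familysect}

In this section we study $\Lambda \cap Y$ for a single slab $Y$.

\begin{Lem}
\label{meridianlem}
Let $H$ be one of the $H_j^\pm$. Let $P \subset H$ be an incompressible surface with no disk or sphere components, and no annuli parallel into $\partial_+ H$. Then some meridian of $H$ meets at most $6x(P) + 1$ components of $\partial_+ H \setminus \partial P$.
\end{Lem}

\begin{proof}
Take an essential disk meeting $P$ minimally. If it misses $P$, we are done. Otherwise an outermost arc gives a boundary compression of $P$ along an essential arc. If the arc lies in an annulus, the result is an essential disk that can be pushed off $P$, and again we are done.

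In the remaining case, perform the boundary compression and delete any boundary parallel annuli that it creates. There are at most two of these. The area has dropped by one, so we can apply induction. Undoing the boundary compression increases the number of components met by the meridian by at most two, and restoring the deleted loops increases it by at most four.
\end{proof}

\begin{Def}
A \textit{reduction} of a component $G$ of $\Lambda \cap Y$ is a component of a surface obtained by compressing $G$ along zero or more disks in $Y \setminus \Lambda$, which is incompressible in $Y$ and is not a sphere or a boundary parallel annulus. We call $G$ \textit{regular} if it has a reduction, and is either incompressible or the only compressible component of $\Sigma_j \cap Y$.
\end{Def}

\begin{Lem}
\label{regularlem}
All but $c$ components of $\Lambda \cap Y$ are regular.
\end{Lem}

\begin{proof}
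An incompressible component is its own reduction, because there are no folds. Apply Lemma~\ref{meridianlem} to $\partial Y \cap H_j^\pm$ to get a meridian on each side of $\Sigma_j$. Every component of $\Sigma_j \setminus \partial Y$ that contains a meridian meets one of these two. At most $c$ blocks contain a part of $\partial Y$ with positive area, and these blocks account for at most $c$ compressible components.

In any other block, both meridians miss $\partial Y$. They lie in one component $G$ of $\Sigma_j \setminus \partial Y$, and no other component contains a meridian. Suppose $G \subset Y$. Compress $G$ as much as possible into $H_j^\pm \cap Y$ and discard spheres, to get $G^\pm$. These surfaces are incompressible in $Y$. Indeed, the boundary of a compressing disk for $G^+$ can be moved into $G$, and is a meridian by Lemma~\ref{factslem}(2). It misses the disks already used, so it is a meridian of $H_j^+$ by strong irreducibility. This contradicts maximality.

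If $G$ has no reduction, then each component of $G^- \cup G^+$ is an annulus cutting off a solid torus from $Y$. None of these solid tori meets $\Lambda$, since there are no folds. So $G$ is the only part of $\Lambda$ in its component of $Y$. This happens at most $c$ times.
\end{proof}

A \textit{family} in $Y$ is a maximal product $P \times I$, with $\partial P \neq \emptyset$ and $\partial P \times I \subset \partial Y$, bounded by two parallel incompressible components of $\Lambda \cap Y$. If parallel components close up around a circle, we leave out one of the regions between them. The components of $\partial P \times I$ are the \textit{sides} of the family, and its area is $x(P)$.

An incompressible surface in $P \times I$ with essential boundary in the sides is either horizontal or a boundary parallel annulus~\cite[Proposition 3.1]{wald:large}. So every reduction inside a family is horizontal, and distinct families are disjoint.

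\begin{Lem}
\label{familylem}
For each $m$ there is a constant $K = K(q,m)$ such that $Y$ has at most $K$ families of area at most $m$, and all but $K$ components of $\Lambda \cap Y$ of area at most $m$ lie in the interiors of these families.
\end{Lem}

\begin{proof}
Eudave-Mu\~noz and Shor~\cite{es} proved that in a compact orientable irreducible 3-manifold, the number of disjoint, non-parallel, closed incompressible surfaces with first Betti number less than $b$ is bounded in terms of $b$ and the Heegaard genus.

Choose one reduction for each regular component of area at most $m$. These are disjoint. Choose at most $c$ disjoint essential annuli in $\partial Y$ that contain $\Lambda \cap \partial Y$, and double $Y$ along them. The double is irreducible and has Heegaard genus at most $c$. An incompressible surface that boundary compresses along one of these annuli is itself a boundary parallel annulus. So the reductions double to closed incompressible surfaces, and parallel doubles come from parallel reductions. Thus the reductions fall into boundedly many parallel classes.

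In a class, any two reductions of compressible components lie in different blocks, so a thin member of the class lies between them. By Lemma~\ref{factslem}(4), a class of closed surfaces therefore has at most nine members. In any other class, all but four members lie strictly between members that are components of $\Lambda \cap Y$, and so do the components they came from.
\end{proof}

A family is \textit{annular} if $P$ is an annulus. The \textit{body} $Y^\circ$ of a slab is the closure of the complement of its annular families.

\begin{Lem}
\label{bodylem}
An ordinary slab has $n(Y^\circ) \leq 6L + c$ and $a(Y^\circ) \leq 2L + c$. A special slab has $n(Y^\circ) \leq c$ and $a(Y^\circ) \leq c$.
\end{Lem}

\begin{proof}
All but $c$ rectangles lie in annular families, so the first statement follows from Lemma~\ref{partitionlem}. In a special slab, Lemma~\ref{positionlem}(4) allows at most two incompressible components of positive area. If these bound a family, it lies in one block and contains at most $c$ components. By Lemma~\ref{familylem} with $m = 3$, the body then meets at most $c$ components of $\Lambda \cap Y$, each of area at most three. Now apply Lemma~\ref{piecelem}.
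\end{proof}

Fix $m$, and let $Y$ be ordinary. Consider the families in which $P$ is planar and $1 \leq x(P) \leq m$. Cut them along all the incompressible components of $\Lambda \cap Y$ that they contain. The resulting products that contain no irregular component are called \textit{planar cells}. The \textit{core} of $Y$ is the closure of what remains of $Y^\circ$ when the planar cells are removed.

The core is obtained by cutting a product along boundedly many incompressible surfaces of area at most $m$. So its components are simple, and its complexity is bounded in terms of $q$ and $m$.

\begin{Lem}
\label{corelem}
The core $X$ of an ordinary slab satisfies $e(X) \leq 12L/m + K$, where $K$ depends only on $q$ and $m$.
\end{Lem}

\begin{proof}
By Lemma~\ref{piecelem}, it is enough to count the tame sources $Z \subset X$ with $e(Z) = 1$. At most $(12L + c)/m$ of them have $n(Z) > m/2$. Each of the others has genus at most $m/2$, so the components of $Z_+$ have area at most $m$. With at most $K$ exceptions, such a component $G$ is regular and lies inside a family $P \times I$ of area at most $m$. Then $Z$ lies in this family too.

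Since $G$ has a horizontal reduction, $H_1(Z)$ maps onto $H_1(P)$. But $H_1(Z)$ is generated by cores of faces, which are boundary loops of $P$. So $P$ is planar. As $Z$ lies in the core, it must lie in one of the products that contain an irregular component. These contain at most $c$ sources.
\end{proof}

The interior of a planar cell contains at most one component of $\Lambda \cap Y$. So the cell contains at most one lower piece, which we call its \textit{node}. Put $\epsilon(Z) = 1$ if $Z$ is a source and $\epsilon(Z) = 0$ otherwise.

\begin{Lem}
\label{celllem}
If the node $Z$ of a planar cell is a source, then it has a low annulus in every side of the cell. In all cases,
\[ n(Z) - 2\epsilon(Z) \leq \tfrac{3}{2} a(Z). \]
\end{Lem}

\begin{proof}
Let the cell be $P \times I$, where $P$ has $d \geq 3$ boundary loops and area $d - 2$. If the interior misses $\Lambda$, then either $Z$ is a source with $n = d$ and $a = d - 2$, or $n = a = 0$.

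Otherwise, let $G$ be the component in the interior. It is compressible and has a horizontal reduction. So $x(G) \geq d$, and $\partial G$ meets every side, which proves the first statement. Suppose $k_+$ thick and $k_-$ thin walls of the cell lie in $Z$. Since $|\partial G| \leq x(G) + 2$, Lemma~\ref{piecelem} gives
\[ 2a = x(G) + (k_+ - k_-)(d - 2), \qquad n \leq a + 1 + k_+ - k_-. \]
Thus $n - 2\epsilon \leq a$ unless $(k_+, k_-)$ is $(2,0)$ or $(1,1)$. In these two cases $n - 2\epsilon \leq a + 1$ and $a \geq 2$.
\end{proof}

\section{Bands}
\label{bandsect}

We now follow the annular families from slab to slab. Let $Q$ be the union of the annular families in all $N$ slabs. Call a component of $\Lambda \cap Q$ \textit{straight} if it contains no bead. A straight component is an annulus or a torus. By Lemma~\ref{factslem}(3), each thick surface has at most one component that is not straight, and this has area two and at most four boundary loops.

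Cut each annular family along the straight components, and call the resulting solid tori \textit{links}. Mark the boundary loops of the two outer walls of every annular family. There are at most $cN$ marks, so at most $cN$ links are \textit{marked}, meaning that they contain a mark.

A side of an unmarked link either lies in $\partial Q$ or is also a side of a link in the adjacent slab. So the unmarked links are joined into chains. A chain that has both ends in $\partial Q$ is called a \textit{strip}. Its two walls are straight annuli, and its two ends are its \textit{sides}. Strips that share a wall have adjacent sides. A maximal union of strips joined along walls is a \textit{band}. It is a solid torus in which the strips are linearly ordered, and each of its two sides lies on the body of a slab. We say the band \textit{joins} these two slabs.

A band may pass through many slabs, but as a chamber it has only two walls and two faces, all of them annuli.

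\begin{Lem}
\label{bandlem}
There are at most $cN$ bands. The closure $Q'$ of their complement in $Q$ satisfies $a(Q') \leq cN$ and $n(Q') \leq cN$.
\end{Lem}

\begin{proof}
Consider the links just beyond an outer wall of a band. If they were all unmarked, they would form another strip. So one of them is marked. Since a link has two walls, there are at most $cN$ bands.

The set $Q'$ consists of marked links, chains that end on marked links, and closed chains. There are at most $cN$ of the first two kinds. The walls of a closed chain are thin tori, and there are at most $c$ thin tori by~\cite{es} and Lemma~\ref{factslem}(4). Each of these links and chains lies in one block, so its interior meets at most one component of $\Lambda \cap Q$. That component contributes at most one to $a$, and has at most four boundary loops in $\partial Q$.
\end{proof}

In the same way, the interior of a strip contains at most one component $G$ of $\Lambda \cap Q$. So the strip meets the lower compression bodies in at most one component, which we call its \textit{node}. We call the node a source if it meets no thin surface. The proof of Lemma~\ref{piecelem} applies to it unchanged.

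\begin{Lem}
\label{striplem}
If the node $Z$ of a strip is a source, then it has a low annulus in both sides of the strip. In all cases,
\[ n(Z) - 2\epsilon(Z) \leq 2a(Z). \]
\end{Lem}

\begin{proof}
If there is no $G$, then $a = 0$ and $n = 2\epsilon$. Otherwise the bead in $G$ has boundary in both sides of its link, since there are no folds. The annuli of $G$ run straight through the other links, so $\partial G$ meets both sides of the strip. With $k_\pm$ as before, we have $a = 1$ and $n \leq 2 + k_+ - k_-$, which gives the inequality.
\end{proof}

\section{Bounding the genus}
\label{boundsect}

We will choose constants in the order $\eta$, $\Delta$, $D$, $m$, $L$, $\sigma$. From now on, $K$ denotes constants that depend on $q$, $\Delta$, $D$ and $m$, but not on $L$.

Form a graph whose vertices are the $N$ slabs, with one edge for each band and one for each pair of consecutive slabs. It has at most $cN$ edges. Given $\eta > 0$, choose $\Delta \geq 2$ so that at most $\eta N$ slabs have valence greater than $\Delta$. This choice depends only on $q$ and $\eta$. A slab is \textit{good} if it is ordinary and has valence at most $\Delta$. Distances between good slabs are measured in the subgraph that they span. The \textit{waste} is the union of $Q'$ and the bodies of the slabs that are not good. From here on, we consider only the cores of good slabs.

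A \textit{cell} is either a planar cell in a good slab, or a strip of a band that has at least one end on a good slab. The \textit{home} of a planar cell is its slab. The home of a strip is a good slab at one end of its band, the same for the whole band. Two cells are \textit{adjacent} if their sides overlap. Adjacent cells have equal or adjacent homes.

A \textit{run} is a set of consecutive cells in one family or band. The union of a run is a chamber of complexity at most $K$. The cells with a given home form at most $K$ runs, and so do the cells adjacent to a given run.

Let $\Gamma$ be the graph whose vertices are the nodes of all cells, with an edge for each low annulus shared by two nodes. A \textit{bare tree} in a subgraph of $\Gamma$ is a component of the subgraph that is a tree consisting entirely of sources.

\begin{Lem}
\label{voronoilem}
The cells can be partitioned into sets, one for each good slab $Y_j$, with the following properties. The $j$th set is a union of at most $K$ runs, whose homes are within distance $2D$ of $Y_j$. In the subgraph $\Gamma_j$ spanned by its nodes, all but $K$ of the bare trees either have at least $D$ vertices or are entire components of $\Gamma$.
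\end{Lem}

\begin{proof}
Color the good slabs with $K$ ordered colors, so that slabs within distance $4D$ of each other have different colors. Go through the colors in order, and let the \textit{seed} of $Y_j$ be the set of cells with home $Y_j$ that are at distance more than $2D$ from all seeds of earlier colors. Distinct seeds are then more than $2D$ apart, and every cell is within $2D$ of a seed.

Grow the seeds for $2D$ rounds. In each round, every unassigned cell adjacent to one of the current sets joins the adjacent set of earliest color. At the end all cells are assigned, and the $j$th set contains the $D$-neighborhood of its seed. At every stage, each set is obtained from at most $K$ runs by at most $K$ operations of taking neighbors, unions and differences. So it is a union of at most $K$ runs.

Suppose a cell joins the $j$th set in some round. One of its sides overlaps a side of a run that was already in the set. Except for at most $K$ cells, which lie at the ends of these overlaps, its side is contained in the side of the run. If its node is a source, then Lemma~\ref{celllem} or~\ref{striplem} gives an edge from it to a node that was already in the set.

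Following these edges back, we see that all but $K$ bare trees of $\Gamma_j$ contain a node of the seed. Such a tree contains the ball of radius $D$ in $\Gamma$ about that node. So it has at least $D$ vertices or is an entire component of $\Gamma$.
\end{proof}

\begin{Lem}
\label{boundlem}
There are numbers $\sigma$ and $p_1$, depending only on $q$, such that if $\Sigma$ is $\sigma$-minimal then $p \leq p_1$.
\end{Lem}

\begin{proof}
Choose $D \geq 1/\eta$ and $m \geq \Delta^{2D+2}/\eta$. Call a quantity \textit{small} if it is at most an absolute constant times $\eta NL$, plus $KN$. We will show that $p - 1$ is small.

Let $X_j$ be the union of the cells in the $j$th set of Lemma~\ref{voronoilem}. We will apply Lemma~\ref{isolem} to single bands, to single cores, to pairs of cores, to the $X_j$, and to the union of $X_j$ with the cores adjacent to it. Each of these has complexity at most $K$. By Lemma~\ref{bodylem}, each has size at most $KL$. So once $L$ is chosen, we can choose $\sigma$ so that all of them satisfy
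\begin{equation}
\label{isoeq}
e \geq -K.
\end{equation}

Let $\omega$ be the number of low annuli on the boundary of the waste. Let $\beta$ be the number between a cell and a core, and let $\gamma$ be the number between two cores. Let $t_j$ be the number of bare trees in $\Gamma_j$, and put $t = \sum t_j$. Finally, let $W$ and $W'$ be the sums of $a$ over the cells that are planar cells and strips, respectively.

By Lemmas~\ref{bodylem} and~\ref{bandlem}, both $\omega$ and $a(\text{waste})$ are small. By~\eqref{addeq}, \eqref{isoeq} and Lemma~\ref{corelem}, two consecutive cores share at most $24L/m + K$ low annuli. So $\gamma$ is small.

\smallskip
\noindent\textit{The numbers $\beta$ and $t$ are small.}
A component of $\Gamma_j$ that is not a bare tree has at least as many edges as sources. So if $\Gamma_j$ has $v_j$ sources and $E_j$ edges, then
\begin{equation}
\label{edgeeq}
E_j \geq v_j - t_j.
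\end{equation}
Lemma~\ref{piecelem} and~\eqref{addeq} give $e(X_j) \leq v_j - E_j \leq t_j$.

Suppose $X_j$ shares $\beta_j$ low annuli with cores. These cores are within distance $2D+1$ of $Y_j$, so there are at most $\Delta^{2D+2}$ of them. For the union of $X_j$ and these cores, \eqref{addeq}, \eqref{isoeq} and Lemma~\ref{corelem} give
\[ -K \leq t_j + \Delta^{2D+2}(12L/m + K) - \beta_j. \]
Summing over $j$ shows that $\beta - t$ is small.

Every source in $\Gamma$ has a low annulus on the boundary of a body, so there are at most $12NL + KN$ of them. Hence the number of bare trees with at least $D$ vertices is small. Every source in $\Gamma$ has at least two low annuli, so a bare tree that is an entire component of $\Gamma$ has at least two leading to cores or waste. By Lemma~\ref{voronoilem}, $t - (\beta + \omega)/2$ is small. Combining the two estimates shows that $\beta$ and $t$ are small.

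\smallskip
\noindent\textit{The number $W$ is small.}
By~\eqref{edgeeq} and Lemmas~\ref{celllem} and~\ref{striplem},
\[ \sum_j n(X_j) \leq \sum_{Z \in \Gamma} \big(n(Z) - 2\epsilon(Z)\big) + 2t \leq \tfrac{3}{2}W + 2W' + 2t. \]
A low annulus between two different $X_j$ is counted twice on the left, and points into exactly one of them. The other annuli counted there lead to cores or waste. Therefore $\sum i(X_j) \leq \frac{1}{2}\big(\sum n(X_j) + \beta + \omega\big)$. With~\eqref{isoeq}, this gives
\[ -KN \leq \sum_j e(X_j) = \sum_j i(X_j) - W - W' \leq -\tfrac{1}{4}W + t + \tfrac{1}{2}(\beta + \omega). \]
So $W$ is small.

\smallskip
\noindent\textit{The number $p - 1$ is small.}
We have $p - 1 = a(M)$, and $M$ is the union of the planar cells in good slabs, the bands, the cores and the waste. By~\eqref{isoeq}, each band and each core has $a \leq n + K$. The cores have at most $\beta + 2\gamma + \omega$ low annuli on their boundaries.

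A source in a planar cell has $n \geq 3$, so it has $a \geq 1$ by Lemma~\ref{celllem}. By the same lemma, the planar cells have at most $\frac{7}{2}W$ low faces in all. Hence the bands have at most $\frac{7}{2}W + \beta + \omega$ low annuli in their sides. So all four contributions to $a(M)$ are small.

\smallskip
We have shown that $p - 1 \leq c_1 \eta NL + KN$ for an absolute constant $c_1$. Take $\eta = 1/(48c_1)$. This fixes $\Delta$, $D$, $m$ and $K$ in terms of $q$. Take $L \geq 48K$ large enough for Lemma~\ref{partitionlem}, and then choose $\sigma$ as above. We obtain
\[ p - 1 \leq \frac{NL}{24} \leq \frac{p}{2} + \frac{5}{4}qL, \]
which bounds $p$ in terms of $q$.
\end{proof}

\section{Common stabilizations}
\label{proofsect}

We now drop the assumptions made in Section~\ref{slicesect}.

\begin{proof}[Proof of Theorem~\ref{reducethm}]
Choose $\sigma$ and $p_1 \geq 1$ so that Lemma~\ref{boundlem} holds for every Heegaard genus up to $q$, and put $p_0 = qp_1$. We first show that a $\sigma$-minimal splitting of $M$ has genus at most $p_0$.

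By Haken's lemma~\cite{haken}, the splitting is a connected sum of splittings of the prime summands of $M$. There are at most $q$ summands, and each has Heegaard genus at most $q$. Each of these splittings is $\sigma$-minimal, since lowering the genus of one would lower the genus of the sum.

If a summand has cyclic fundamental group, it is $S^3$, $S^1 \times S^2$ or a lens space, by Perelman's work~\cite{mt}. Its unstabilized splittings then have genus at most one~\cite{wald:sphere, bo}. Every other summand is irreducible, and its splitting has genus at most $p_1$ by Lemma~\ref{boundlem}. This proves the claim.

Now let $\Sigma$ be any splitting of genus $p$. If it is not $\sigma$-minimal, replace it by a splitting of smaller genus with which it has a common stabilization of genus $p + \sigma$, and repeat. We eventually reach a $\sigma$-minimal splitting, which has genus at most $p_0$. A stabilization is determined by its genus, so all the splittings in this sequence have the same stabilization of genus $p + \sigma$.
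\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
By Theorem~\ref{reducethm}, each of the two splittings has a common stabilization of genus $p + \sigma$ with a splitting of genus at most $p_0$. Johnson~\cite[Theorem 1]{upper} proved that splittings of genera $k$ and $k'$ have a common stabilization, respecting labels, of genus at most $\frac{3}{2}k + 2k' - 1$. So the two small splittings have a common stabilization of genus $4p_0$. All four therefore have the same stabilization of genus $p + \sigma + 4p_0$, and we take $s(q) = \sigma + 4p_0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{maincoro}]
A manifold with a genus $q$ splitting has Heegaard genus at most $q$, which gives the first statement. For the second, apply Theorem~\ref{mainthm} to $(\Sigma, H^-, H^+)$ and $(\Sigma, H^+, H^-)$.
\end{proof}

\end{document}
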